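\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\V}{\mathcal V}
\newcommand{\G}{\mathcal G}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\title{Uniform bounds for marginal densities\\ in logarithmic codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be a bounded probability density on $\R^n$ and let $n-k\ge 1000\log_2 n$. We show that, outside a set of $k$-dimensional subspaces of Haar measure $e^{-kn}$, the marginal of $f$ is at most $(C\norm f_\infty^{1/n})^k$ at every point. In this range, this removes the exceptional set of points from a theorem of Dann, Paouris and Pivovarov and gives small-ball probabilities with the optimal exponent. The result comes from an affinely invariant inequality for maximal sections, previously known for $k<n/2$ with dimension-dependent constants. The inequality also gives the conjectured mixed-norm estimates for the transform over planes of dimension at least $1000\log_2 n$.
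\end{abstract}

\section{Introduction}

Does a typical marginal of a bounded density remain bounded? For a density $f$ on $\R^n$ and a subspace $E$ in the Grassmannian $G_{n,k}$, the marginal on $E$ is
\[
f_E(x)=\int_{x+E^\perp}f(y)\dd y\qquad(x\in E).
\]
For product densities, Rudelson and Vershynin \cite{RV} bounded $f_E$ on every subspace. For arbitrary bounded densities, Dann, Paouris and Pivovarov \cite{DPP} proved that, with probability at least $1-2e^{-kn}$ for the Haar measure $\mu_{n,k}$,
\begin{equation}\label{eq:pt}
f_E(x)^{1/k}\le C\norm f_\infty^{1/n}
\end{equation}
for all $x$ outside a set of marginal measure $e^{-kn}$. Besicovitch sets show that exceptional points are unavoidable when $k=n-1$. We prove that they disappear once the codimension is logarithmic in $n$.

\begin{theorem}\label{thm:main}
Let $f$ be a bounded probability density on $\R^n$, and let $k\ge1$ satisfy $n-k\ge1000\log_2n$. There is $\mathcal A\subseteq G_{n,k}$ with $\mu_{n,k}(\mathcal A)\ge1-e^{-kn}$ such that \eqref{eq:pt} holds for every $E\in\mathcal A$ and every $x\in E$, with an absolute constant $C$.
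\end{theorem}

In particular, if $X$ has density $f$ and $E\in\mathcal A$, then for all $z\in E$ and $\varepsilon>0$,
\[
\mathbb P\big(|P_EX-z|\le\varepsilon\sqrt k\big)\le\big(C\varepsilon\norm f_\infty^{1/n}\big)^k .
\]
The exponent $k$ is optimal; the one obtained in \cite{DPP} is $kn/(n+1)$.

Theorem \ref{thm:main} follows from an integral inequality. A functional form of the Busemann--Straus--Grinberg inequality \cite[Theorem 1.2]{DPP} bounds the $n$-th moment of the central section $f_E(0)$. We bound the same moment of the largest parallel section.

\begin{theorem}\label{thm:int}
Let $k\ge1$, and suppose that $k\le n/3$ or $n-k\ge1000\log_2n$. For every non-negative, bounded, integrable $f$ on $\R^n$,
\begin{equation}\label{eq:int}
\int_{G_{n,k}}\norm{f_E}_\infty^n\dd\mu_{n,k}(E)\le C^{kn}\norm f_1^{n-k}\norm f_\infty^{k}.
\end{equation}
\end{theorem}

The power $n$ cannot be increased, and the resulting tail bound is optimal up to the value of $C$ (Lemma \ref{lem:sharp}).

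Put $d=n-k$. The map $f\mapsto(f_E)_E$ is the $d$-plane transform, and \eqref{eq:int} is its endpoint estimate. With a constant depending on $n$, it is due to D.~Oberlin and Stein \cite{OS} for $k=1$ and to Drury \cite{Dr86}, building on Christ \cite{Ch}, for $k<n/2$. For $k\ge n/2$ the closest results are local. Bourgain \cite{Bo} bounded $E\mapsto\norm{f_E}_\infty$ when $2^{d-1}+d\ge n$, for $f\in L^p$ supported in a fixed ball and $p$ large. R.~Oberlin enlarged the range to $(1+\sqrt2)^{d-1}+d>n$ \cite{Ob10}, and obtained $L^p\to L^p$ bounds for $p$ about $n/(d-\log_2n)$ \cite{Ob07}. These estimates deteriorate with the diameter of the support and do not reach the $n$-th moment at the critical exponent $p=n/d$. See \cite{Li} for a recent account.

To state what \eqref{eq:int} gives here, write $\norm{Tf}_{q,r}$ for the $L^q(G_{n,k})$-norm of $E\mapsto\norm{f_E}_r$.

\begin{corollary}\label{cor:T}
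Let $1000\log_2n\le d\le n-1$ and $k=n-d$. With constants depending on $n$ and the exponents:
\begin{itemize}
\item[(i)] $\norm{Tf}_{n,\infty}\lesssim\norm f_{L^{n/d,1}}$;
\item[(ii)] $\norm{Tf}_{q,r}\lesssim\norm f_p$ if $1\le p<n/d$, $\;n/p-k/r=d$ and $q\le kp'$;
\item[(iii)] $\norm{Tf}_{q,\infty}\lesssim\norm f_p$ if $p>n/d$, $\;q\le dp$ and $f$ is supported in the unit ball.
\end{itemize}
\end{corollary}

The conditions in (ii) are necessary. Christ \cite{Ch} proved their sufficiency when $p\le(n+1)/(d+1)$ or $p\le2$. Parts (iii) and (ii) give Conjectures 1.1 and 1.2 of \cite{Ob07}, respectively, for these $d$.

One expects \eqref{eq:int} for all $d\ge2$, and we do not prove this. Any range with $d=o(\log n)$ would be progress on the $(n,d)$-Besicovitch conjecture; see Section \ref{sec:remarks}.

\medskip
\noindent{\bf Organization:} Section \ref{sec:prelim} collects background and two lemmas on determinants. In Section \ref{sec:par} we bound the measure of the set of parallelepipeds that a given set fills substantially. The proof is an affinely invariant version of the scheme of Bourgain and R.~Oberlin, in which one $L^2$ smoothing step is followed by repeated use of the X-ray transform. Section \ref{sec:plane} shows that a plane carrying mass produces many such parallelepipeds, however sparsely the mass is distributed. This step yields the sharp exponents. Its choice of scale is in the spirit of Wolff's two-ends reduction \cite{Wo} and of Gressman's work on determinant functionals \cite{Gr}. The determinant-weighted $L^2$ identities used throughout go back to Drury \cite{Dr84} and Christ \cite{Ch}. Theorem \ref{thm:int} and Corollary \ref{cor:T} are proved in Section \ref{sec:int}, and Theorem \ref{thm:main} in Section \ref{sec:marg}.

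\section{Preliminaries}\label{sec:prelim}

The letters $c,C$ denote positive absolute constants that may change from line to line. We write $|\cdot|$ for Lebesgue measure and the Euclidean norm, $\dd E$ for Haar probability measure on a Grassmannian, and $\hat f(\xi)=\int f(x)e^{-2\pi i\langle x,\xi\rangle}\dd x$. The volume $\omega_m$ of the unit ball of $\R^m$ satisfies $m^{-m/2}\le\omega_m\le6$ and $m\omega_m\le36$. A tuple of vectors is identified with the matrix having these columns. Throughout,
\[
d=n-k,\qquad s=s_n=\lceil\log_2n\rceil+3 .
\]
Note that $200s_n\le1000\log_2n$.

We take $f$ Borel with $f\le\norm f_\infty$ everywhere, and $\norm{f_E}_\infty$ is the supremum over all $x\in E$. It suffices to prove \eqref{eq:int} when
\begin{equation}\label{eq:norm}
0\le f\in C_c(\R^n),\qquad\norm f_1=\norm f_\infty=1 .
\end{equation}
Indeed, scaling gives all non-negative $f\in C_c$, and monotone convergence gives lower semicontinuous $f$. A general $f$ has a lower semicontinuous majorant with the same supremum and almost the same integral.

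We use three known results. The first is the Blaschke--Petkantschin formula \cite[Section 7.2]{SW}: for Borel $G\ge0$ and $1\le m<n$,
\begin{equation}\label{eq:BP}
\int_{(\R^n)^m}G(V)\dd V=b_{n,m}\int_{G_{n,m}}\int_{F^m}G(V)\,|\det V|^{n-m}\dd V\dd F,
\end{equation}
where the determinant is taken in $F$ and $b_{n,m}=\prod_{i=0}^{m-1}\frac{(n-i)\omega_{n-i}}{(m-i)\omega_{m-i}}\ge n^{-Cnm}$.

The second is \cite[Theorem 1.3]{DPP}, with the constant evaluated as in the proof of Theorem 6.1 there. Under \eqref{eq:norm}, for $1\le m<n$,
\begin{equation}\label{eq:DPP}
\int_{G_{n,m}}\norm{f_H}_{n+1}^{n+1}\dd H\le C^{mn}.
\end{equation}

The third is the Furstenberg--Tzkoni formula \cite{FT}, in polar form. For an ellipsoid $\mathcal E\subset\R^d$ and $1\le m<d$,
\begin{equation}\label{eq:FT}
\int_{G_{d,m}}|P_F\mathcal E|^{-d}\dd F=\omega_m^{-d}\,(\omega_d/|\mathcal E|)^m .
\end{equation}

\begin{lemma}\label{lem:john}
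Let $q\ge1$, and let $\sigma$ be a measure on $\R^m$ with a finite density such that
$Y=\int|\det(\xi_1,\dots,\xi_m)|^q\dd\sigma^{\otimes m}<\infty$.
After a volume-preserving linear change of variables,
$\int|\xi|^q\dd\sigma\le m^{3q/2}Y^{1/m}$.
\end{lemma}

\begin{proof}
Assume $\sigma\ne0$ and $m\ge2$, and put $N(z)=(\int|\langle z,\xi\rangle|^q\dd\sigma)^{1/q}$. By Fubini's theorem, the subspace $\{N<\infty\}$ contains $\xi_1\wedge\dots\wedge\xi_{m-1}$ for $\sigma^{\otimes(m-1)}$-almost every tuple. As $\sigma$ is absolutely continuous, this subspace is $\R^m$ and $N$ is a norm. By John's theorem we may assume $R|z|\le N(z)\le\sqrt m\,R|z|$ for some $R>0$.

The determinant is the product of the distances from $\xi_i$ to the span of its predecessors. Integrating in $\xi_m,\dots,\xi_1$ in turn gives $Y\ge R^{qm}$. Finally, $(\int|\xi|^q\dd\sigma)^{1/q}\le\sum_iN(e_i)\le m^{3/2}R$.
\end{proof}

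\begin{lemma}\label{lem:tail}
Let $h:\R^m\to[0,1]$, let $N>2m$ be an integer, and let
\[
Y=\int_{(\R^m)^m}\prod_{i=1}^m h(\xi_i)^2\,|\det(\xi_1,\dots,\xi_m)|^{N-m}\dd\xi .
\]
Suppose $m^{3/2}Y^{1/(mN)}\le\Lambda$, where $0<\Lambda<\infty$. After a volume-preserving linear change of variables, for all $R>0$ and all integers $0\le r<N/2-m$,
\[
\int_{|\xi|>R}h\,|\xi|^r\dd\xi\le6\Lambda^{N/2}R^{m+r-N/2},\qquad\int h\,|\xi|^r\dd\xi\le12\Lambda^{m+r}.
\]
\end{lemma}

\begin{proof}
Lemma \ref{lem:john} gives $\int h^2|\xi|^{N-m}\dd\xi\le\Lambda^N$, and the first bound follows by Cauchy--Schwarz. For the second, take $R=\Lambda$ and use $h\le1$ on $\{|\xi|\le\Lambda\}$.
\end{proof}

\section{An affinely invariant bound for parallelepipeds}\label{sec:par}

For $v\in\R^n$ let $A_vg(x)=\int_0^1g(x+tv)\dd t$. For $V=(v_1,\dots,v_s)$ let $A_V=A_{v_1}\cdots A_{v_s}$, so that $A_Vg(x)$ is the average of $g$ over $x+V[0,1]^s$. In this section $\norm\cdot_\infty$ is the essential supremum.

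\begin{proposition}\label{prop:par}
Let $n\ge2$ and $s=s_n$. If $K\subset\R^n$ has finite measure and $0<\lambda\le1$, then
\[
\big|\{V\in(\R^n)^s:\norm{A_V\one_K}_\infty>\lambda\}\big|\le(n/\lambda)^{Cns}|K|^s .
\]
\end{proposition}

\begin{proof}
By scaling, assume $|K|=1$. Put $f=\one_K$, $p=3n$ and $\bar p=2^sp$.

\emph{Step 1: each vector doubles the exponent.} For $q\ge p$, H\"older's inequality gives
\[
|A_vg(x)|^{2q}\le3^{q}\int_0^1\!\!\int_0^1|g(x+tv)|^q|g(x+t'v)|^q\,|t-t'|^n\dd t\dd t',
\]
because $\iint|t-t'|^{-n/(q-1)}\le\iint|t-t'|^{-1/2}<3$. The map $(x,v)\mapsto(x+tv,x+t'v)$ has Jacobian $|t-t'|^n$, so $\int\norm{A_vg}_{2q}^{2q}\dd v\le3^q\norm g_q^{2q}$. Thus there is a function $Z\ge0$, depending on $g$ and $q$, with
\begin{equation}\label{eq:hyp}
\norm{A_vg}_{2q}\le2Z(v)^{1/(2q)}\norm g_q,\qquad\int Z(v)\dd v\le1 .
\end{equation}

\emph{Step 2: the first vector smooths.} Let $g=A_{v_1}f$, $\dd\sigma=|\hat g|^2\dd\xi$ and $Y(v_1)=\int|\det|\dd\sigma^{\otimes n}$. We have $|\hat g(\xi)|^2=|\hat f(\xi)|^2\psi(\langle v_1,\xi\rangle)$, where $\psi(t)=(\sin\pi t/\pi t)^2$ has integral $1$. Integrating first in $v_1$ cancels the determinant, so $\int Y\dd v_1=\norm f_2^{2n}=1$. Let $Z_1=(Y+Z)/2$, with $Z$ from \eqref{eq:hyp} for $f$ and $q=p$. By Lemma \ref{lem:john}, for almost every $v_1$ the convex body
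\[
D=\Big\{z:4\pi\int|\langle z,\xi\rangle|\dd\sigma(\xi)\le1\Big\}
\]
has volume at least $n^{-Cn}/Z_1(v_1)$.

For $l\ge0$ let $\mu_l$ be the uniform probability density on $2^{-l}D$ and let $g_l=g-g*\mu_l$. Put $g_{-1}=g$. Since $|e^{i\theta}-1|^2\le2|\theta|$, Plancherel's theorem gives $\norm{g_l}_2^2\le2^{-l}$. As $|g_l|\le1$, this yields $\norm{g_l}_{2p}\le2^{-l/(2p)}$. Also $\norm{g_l}_{2p}\le2\norm g_{2p}\le8Z_1^{1/(2p)}$. Taking the geometric mean,
\begin{equation}\label{eq:gl}
\norm{g_l}_{2p}\le3\cdot2^{-l/(4p)}Z_1^{1/(4p)}\qquad(l\ge-1).
\end{equation}

\emph{Step 3: summation.} In $L^2$ we have the telescoping identity
\[
g=g*\mu_0+\sum_{l\ge0}(g_l*\mu_{l+1}-g_{l+1}*\mu_l).
\]
Apply $A_{V'}$ with $V'=(v_2,\dots,v_s)$. By H\"older's inequality,
\[
\norm{A_Vf}_\infty\le2\sum_{l\ge-1}|2^{-l-1}D|^{-1/\bar p}\,\norm{A_{V'}g_l}_{\bar p}.
\]
Iterating \eqref{eq:hyp} gives functions $Z_{i,l}(v_1,\dots,v_i)$ with $\int Z_{i,l}\dd v_i\le1$ and
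\[
\norm{A_{V'}g_l}_{\bar p}\le2^{s-1}\norm{g_l}_{2p}\prod_{i=2}^sZ_{i,l}^{1/(2^ip)} .
\]
For $i\ge2$ put $Z_i=\sum_{l\ge-1}(l+3)^{-2}Z_{i,l}$. Then $\int Z_i\dd v_i\le1$ and $Z_{i,l}\le(l+3)^2Z_i$. Since $8n\le2^s\le16n$, we have $n/\bar p\le1/(8p)$. By \eqref{eq:gl}, the sum over $l$ is therefore controlled by $\sum_l2^{-l/(8p)}(l+3)^{1/p}\le Cp^2$. We conclude that, almost everywhere,
\begin{equation}\label{eq:prod}
\norm{A_Vf}_\infty\le n^C\prod_{i=1}^sZ_i^{\theta_i},\qquad\theta_1=\frac1{4p}+\frac1{\bar p},\qquad\theta_i=\frac1{2^ip}\quad(i\ge2).
\end{equation}
Note that $\theta_1\ge\dots\ge\theta_s$.

\emph{Step 4: symmetry.} Let $\V$ be the part of the level set in which all $|v_i|\le R$, and assume $|\V|>1$. Choose $V$ uniformly in $\V$, and let $\eta_i$ be the conditional differential entropy of $v_i$ given $v_1,\dots,v_{i-1}$. These numbers are finite, and their sum is $\log|\V|$. The operators $A_v$ commute, so $\V$ is invariant under permutations of the vectors. Hence $\eta_1\ge\dots\ge\eta_s$.

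Since $\int Z_i\dd v_i\le1$, Jensen's inequality gives $\E\log Z_i\le-\eta_i$. By \eqref{eq:prod} and Chebyshev's sum inequality,
\[
\log(n^C/\lambda)\ge\sum_i\theta_i\eta_i\ge\frac1s\sum_i\theta_i\sum_i\eta_i\ge\frac{\log|\V|}{4ps}.
\]
Letting $R\to\infty$ completes the proof.
\end{proof}

\section{From planes to parallelepipeds}\label{sec:plane}

In this section $s=s_n$, $d\ge200s$ and $j=d-s$; in particular $d\ge800$. With $e_0=0$, define the cubes
\[
Q_i=e_i+(-d^{-4},d^{-4})^d\quad(0\le i\le d),\qquad R_i=e_i+(-d^{-2},d^{-2})^j\quad(0\le i\le j).
\]
If $U$ is a square matrix of order at most $d$ and the entries of $U-\mathrm{Id}$ are at most $\delta\le2d^{-2}$ in modulus, then $|\log\det U|\le2d^2\delta$. In particular, $(\det U)^{2d}\in[\frac12,2]$ when $\delta\le4d^{-4}$.

For a continuous $f\ge0$ on $\R^N$, $v\in(\R^N)^j$ and $\beta>0$, define the open sets
\begin{align*}
K(f,v,\beta)&=\Big\{x\in\R^N:\int_{R_i}f(x+vt)\dd t>\beta\text{ for all }0\le i\le j\Big\},\\
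\V(f,\beta)&=\big\{(v,V)\in(\R^N)^j\times(\R^N)^s:A_V\one_{K(f,v,\beta)}(x)>2^{-s-1}\text{ for some }x\big\}.
\end{align*}
We regard $\V(f,\beta)$ as a set of $d$-tuples. If $\tau:\R^d\to\R^N$ is affine with linear part $\dot\tau$, then
\begin{equation}\label{eq:transfer}
W\in\V(f\circ\tau,\beta)\quad\Longrightarrow\quad\dot\tau W\in\V(f,\beta).
\end{equation}
We bound the size of $\V$ from above in $\R^n$, and from below in a single $d$-plane.

\begin{lemma}\label{lem:upper}
If $f$ satisfies \eqref{eq:norm}, then $|\V(f,\beta)|\le n^{Cns}\beta^{-d}$.
\end{lemma}

\begin{proof}
Write $K_v=K(f,v,\beta)$. Markov's inequality gives $|K_v|\le1/\beta$. Changing variables from $(x,v)$ to $(x+vt_i)_{i=0}^j$, we also get
\[
\int|K_v|\dd v\le\beta^{-j-1}\int_{R_0\times\dots\times R_j}|\det(t_1-t_0,\dots,t_j-t_0)|^{-n}\dd t\le C^n\beta^{-j-1}.
\]
The function $A_V\one_{K_v}$ is lower semicontinuous, so its supremum equals its essential supremum. Proposition \ref{prop:par} now gives $|\V(f,\beta)|\le n^{Cns}\int|K_v|^s\dd v\le n^{C'ns}\beta^{-d}$.
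\end{proof}

The next lemma places mass near all the vertices of a simplex.

\begin{lemma}\label{lem:simplex}
Let $u\ge0$ on $\R^d$ have integral $m\in(0,\infty)$, and let $L_0\ge-1$ be an integer. Suppose $\int_{\mathcal E}u\le m/2$ for every ellipsoid $\mathcal E$ of volume $me^{L_0}$. Then there are an integer $L>L_0$ and an affine map $\tau$ of $\R^d$ such that
\[
|\det\dot\tau|\ge d^{-Cd}me^L,\qquad\int_{Q_i}u\circ\tau>\alpha_L:=d^{-C_1d}(L+2)^{-2}e^{-L}\quad(0\le i\le d),
\]
where $C_1$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $\nu$ be the measure with density $u/m$, and let $M(L)$ be the supremum of $\nu(\mathcal E)$ over ellipsoids of volume $me^L$. Since $M(L_0)\le1/2$ and $M(L)\to1$, some $L>L_0$ satisfies
\[
M(L)-M(L-1)>\kappa:=\tfrac12(L+2)^{-2}.
\]
Take an ellipsoid $B$ of volume $me^L$ with $\nu(B)>M(L-1)+\kappa$, and use affine coordinates in which $B$ is the unit ball.

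Put $\delta=1/(5\sqrt d)$. The part of $B$ within distance $\delta$ of a hyperplane lies in an ellipsoid with one semi-axis $\delta\sqrt d$ and the others $\sqrt{d/(d-1)}$. Its volume is at most $\sqrt e\,\omega_d/5<\omega_d/e$. So the rest of $B$ has $\nu$-measure greater than $\kappa$.

Let $r=d^{-6}$, and call $x\in B$ \emph{heavy} if $\nu(B(x,r))\ge\kappa(r/3)^d$. The other points of $B$ are covered by at most $(3/r)^d$ balls of radius $r$ with non-heavy centres, so they have measure at most $\kappa$. Thus every hyperplane is at distance more than $\delta$ from some heavy point.

The heavy points form a compact set. Choose heavy $x_0,\dots,x_d$ spanning a simplex of maximal volume, and let $\tau e_i=x_i$. By maximality, each barycentric coordinate has modulus at most $1$ at every heavy point. It vanishes on a hyperplane, so its gradient has length at most $1/\delta$. Hence $\tau Q_i\supset B(x_i,r)$, and Hadamard's inequality gives $\delta^d\le|\det\dot\tau|\le2^d$. Returning to the original coordinates multiplies $|\det\dot\tau|$ by $me^L/\omega_d$. Since $\int_{Q_i}u\circ\tau=m\,\nu(\tau Q_i)/|\det\dot\tau|$, both claims follow.
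\end{proof}

The point of the following lower bound is that the power of $\alpha$ is only a small fraction of $n$.

\begin{proposition}\label{prop:lower}
Let $u:\R^d\to[0,1]$ be continuous, with $\int_{Q_i}u>\alpha>0$ for $0\le i\le d$. Put $\beta=\frac12d^{-3s}\alpha$. Then
\[
\int_{\V(u,\beta)}|\det W|^k\dd W\ge n^{-Cnd}\,\alpha^{11ns/d}.
\]
\end{proposition}

\begin{proof}
Note that $\alpha<|Q_0|\le d^{-3d}$. Choose continuous probability densities $u_i\le u/\alpha$ with compact support in $Q_i$.

Given $J\subset\{1,\dots,d\}$ of size $s$, let $I=\{0,\dots,d\}\setminus J$. Write points of $\R^d$ as $(t',t'')$, where $t''\in\R^s$ consists of the coordinates in $J$. Let $Q_i'\subset\R^j$ be the projection of $Q_i$. For an $s\times j$ matrix $B$ and $a\in\R^s$, put
\[
g^B(a)=\int_{\R^j}g(t',a+Bt')\dd t' .
\]
Let $\G_J$ be the open set of those $B$ for which some $a$ satisfies $u_i^B(a)>d^{-3}$ for all $i\in I$.

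\emph{Step 1: $|\G_J|\ge2\alpha^{3s}$ for some $J$.} Let $X_0,\dots,X_d$ be independent, with densities $u_0,\dots,u_d$. The points $X_i$, $i\in I$, lie on a unique graph $t''=a_J+B_Jt'$. The substitution $x_i=(t_i',a+Bt_i')$, $i\in I$, has Jacobian $|\det(t_i'-t_0')_{i\in I\setminus\{0\}}|^s$, which lies in $[\frac12,2]$ when $t_i'\in Q_i'$. Therefore $(a_J,B_J)$ has density at most $2\prod_{i\in I}u_i^B(a)$. For the same reason,
\begin{equation}\label{eq:graph}
\iint\prod_{i\in I}g_i^B(a)\dd a\dd B\le2\prod_{i\in I}\int g_i
\end{equation}
for any $g_i\ge0$ supported in $Q_i'\times\R^s$.

Fix $i\in I$, and let $g_i$ be the uniform probability density on $Q_i'\times[-\frac12,\frac12]^s$. The entries of $a_J$ and $B_J$ are at most $d^{-2}$ in modulus, so $g_i^{B_J}(a_J)=1$. Applying \eqref{eq:graph} with this $g_i$, and with $g_l=u_l$ for $l\ne i$, gives
\[
\mathbb P\big(u_i^{B_J}(a_J)\le d^{-3}\big)\le4d^{-3}.
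\]
Now fix $M=\lfloor d/s\rfloor$ disjoint sets $J$. By a union bound, with probability at least $1/2$ we have $B_J\in\G_J$ for all of them.

The matrix $S=(X_1-X_0,\dots,X_d-X_0)$ has density at most $\alpha^{-d}$, and the entries of $S-\mathrm{Id}$ and $S^{-1}-\mathrm{Id}$ are at most $4d^{-4}$ in modulus. Inversion has Jacobian $|\det S|^{-2d}$, so $S^{-1}$ has density at most $2\alpha^{-d}$. The rows of $S^{-1}$ indexed by $J$ annihilate the graph of $B_J$. They thus form the matrix $(-UB_J,\,U)$, where $U$ is the $J\times J$ block of $S^{-1}$. Lebesgue measure on these rows is $|\det U|^j\dd U\dd B\le2\dd U\dd B$. Each block $U$, and each remaining row, ranges over a set of measure at most $1$. Different sets $J$ use different rows, so
\[
\tfrac12\le2^{M+1}\alpha^{-d}\prod_J|\G_J| .
\]
If every $|\G_J|$ were less than $2\alpha^{3s}$, then, as $sM\ge d/2$, the right side would be at most $2^{2M+1}\alpha^{d/2}<\frac12$. This proves the claim. Permuting coordinates, we may assume that it holds for $J=\{j+1,\dots,d\}$.

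\emph{Step 2: the sections persist under translation.} Let $h=\max_{0\le i\le j}|\hat u_i|$, so that $h\le1$ and $\norm h_2^2\le d/\alpha$. The Fourier transform of $u_i^B$ at $\xi\in\R^s$ is $\hat u_i(-B^*\xi,\xi)$. Put
\[
Y_B=\int_{(\R^s)^s}\prod_{l=1}^sh(-B^*\xi_l,\xi_l)^2\,|\det(\xi_1,\dots,\xi_s)|^j\dd\xi .
\]
The map $B\mapsto(B^*\xi_l)_l$ has Jacobian $|\det(\xi_1,\dots,\xi_s)|^j$, so $\int Y_B\dd B=\norm h_2^{2s}$. By Markov's inequality, the set $\G=\{B\in\G_J:Y_B\le d^s\alpha^{-4s}\}$ has measure at least $\alpha^{3s}$.

Fix $B\in\G$ and a corresponding $a$. Apply Lemma \ref{lem:tail} with $m=r=s$, $N=d$ and $\Lambda=2s^{3/2}\alpha^{-4/d}$. In suitable volume-preserving coordinates, Fourier inversion gives $|\partial_z^su_i^B|\le12(2\pi|z|\Lambda^2)^s$. Hence there is a centred ellipsoid $D\subset\R^s$ such that
\[
|D|\ge d^{-Cs}\alpha^{8s/d},\qquad\norm{\partial_z^su_i^B}_\infty\le\tfrac12d^{-3}\quad(z\in D,\ 0\le i\le j).
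\]

For $z\in D$ consider $\varphi(y)=u_i^B(a+yz)$ on $[0,1]$. We claim that $\{\varphi\le d^{-3s}\}$ has measure at most $1/(2d)$. Otherwise it contains $s$ points at mutual distances at least $d^{-2}$. Lagrange interpolation at these points then gives
\[
\varphi(0)\le s\,d^{2(s-1)}d^{-3s}+\tfrac12d^{-3}<d^{-3},
\]
contrary to the choice of $a$. Consequently the set
\[
\Gamma=\{a'\in\R^s:u_i^B(a')>d^{-3s}\text{ for all }0\le i\le j\}
\]
contains at least half of each segment $[a,a+z]$ with $z\in D$.

If $Z\in(D/s)^s$, then $Z[0,1]^s\subset D$. Integrating along rays from the origin, we obtain
\begin{equation}\label{eq:dens}
\big|\{\theta\in[0,1]^s:a+Z\theta\in\Gamma\}\big|\ge\int_0^{1/2}sy^{s-1}\dd y=2^{-s}.
\end{equation}

\emph{Step 3: counting tuples.} Let $B\in\G$ and $Z\in(D/s)^s$. Let $U$ and $U'$ be $j\times j$ and $j\times s$ matrices such that the entries of $U-\mathrm{Id}$ and $U'$ are at most $d^{-5}$ in modulus. Define
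\[
W=(w,W')=\begin{pmatrix}U&U'\\BU&BU'+Z\end{pmatrix}.
\]
For $\theta\in[0,1]^s$ put $a'=a+Z\theta$ and $x_\theta=(0,a)+W'\theta$. Then $x_\theta+wt=(t',a'+Bt')$ with $t'=U'\theta+Ut$. Since $U'\theta+UR_i\supset Q_i'$,
\[
\int_{R_i}u(x_\theta+wt)\dd t\ge\tfrac12\alpha\,u_i^B(a')\qquad(0\le i\le j).
\]
So $x_\theta\in K(u,w,\beta)$ whenever $a'\in\Gamma$, and \eqref{eq:dens} shows that $W\in\V(u,\beta)$.

The map $(U,U',B,Z)\mapsto W$ is injective with Jacobian $|\det U|^s$, and $\det W=\det U\det Z$. Moreover,
\[
\int_{(D/s)^s}|\det Z|^k\dd Z\ge(d^{-Cs}|D|)^{k+s}.
\]
To see this, map $D/s$ linearly onto the unit ball and keep the matrices within $1/(8s^2)$ of $\frac12\mathrm{Id}$ in each entry. Altogether, the integral in the statement is at least
\[
2^{-n}d^{-5d^2}\alpha^{3s}\big(d^{-Cs}\alpha^{8s/d}\big)^{k+s}\ge n^{-Cnd}\alpha^{11ns/d}.\qedhere
\]
\end{proof}

\section{Integral inequalities on $G_{n,k}$}\label{sec:int}

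Let $f$ satisfy \eqref{eq:norm} and write $m(E)=\norm{f_E}_\infty$. For an integer $L_0\ge-1$, let $\Omega(L_0)$ be the set of $E\in G_{n,k}$ such that $\int_{\mathcal E}f\le m(E)/2$ for every $d$-dimensional ellipsoid $\mathcal E$ of volume $m(E)e^{L_0}$ contained in a translate of $E^\perp$. Since $f\le1$, we have $\Omega(-1)=G_{n,k}$.

\begin{proposition}\label{prop:rough}
If $k\ge n/3$ and $d\ge200s_n$, then
\[
\int_{\Omega(L_0)}m(E)^n\dd E\le n^{Cnd}e^{-nL_0/5}.
\]
In particular, \eqref{eq:int} holds with $n^{Cnd}$ in place of $C^{kn}$.
\end{proposition}

\begin{proof}
For $L\ge0$ let $\beta_L=\frac12d^{-3s}\alpha_L$ and
\[
\Psi_L(E)=\int_{(E^\perp)^d\cap\V(f,\beta_L)}|\det V|^k\dd V .
\]
By \eqref{eq:BP} and Lemma \ref{lem:upper}, $\int\Psi_L\dd E\le n^{Cnd}\alpha_L^{-d}$.

Given $E\in\Omega(L_0)$, apply Lemma \ref{lem:simplex} to $f$ on a translate of $E^\perp$ on which its integral is $m(E)$. This gives $L>L_0$ and an affine parametrization $\tau$ of that translate. By \eqref{eq:transfer} and Proposition \ref{prop:lower} for $u=f\circ\tau$,
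\[
\Psi_L(E)\ge|\det\dot\tau|^n\,n^{-Cnd}\alpha_L^{11ns/d}\ge n^{-C'nd}\,m(E)^ne^{nL}\alpha_L^{11ns/d}.
\]
Summing over the possible values of $L$ and integrating,
\begin{align*}
\int_{\Omega(L_0)}m(E)^n\dd E&\le n^{Cnd}\sum_{L>L_0}e^{-nL}\alpha_L^{-d-11ns/d}\\
&\le n^{C'nd}\sum_{L>L_0}(L+2)^{4n}e^{-(k-11ns/d)L}.
\end{align*}
Finally, $k-11ns/d\ge n/4$ and $(L+2)^{4n}e^{-nL/20}\le C^n$.
\end{proof}

It remains to make the constant absolute and to treat small $k$. Both steps use \eqref{eq:DPP}.

\begin{proof}[Proof of Theorem \ref{thm:int} for $k>n/3$]
We must show that $\int m(E)^n\dd E\le C^{n^2}$. Put $d_0=200s_n$. If $d=d_0$, Proposition \ref{prop:rough} suffices, so assume $d>d_0$. Let $L_0=\lceil n^{3/2}\rceil$. By the same proposition, $\Omega(L_0)$ contributes at most $C^{n^2}$.

Let $n'=k+d_0$. For $H\in G_{n,n'}$ and $\ell>0$, let $K_{H,\ell}=\{f_H>\ell\}$, an open subset of $H$ of measure at most $1/\ell$. For a $k$-dimensional $E\subset H$, let $\Phi_\ell(E,H)$ be the supremum of the marginal of $\one_{K_{H,\ell}}$ on $E$, and put
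\[
\Theta(E,H)=\int_0^\infty\ell^{\,n+d_0-1}\,\Phi_\ell(E,H)^{n'}\dd\ell .
\]
Proposition \ref{prop:rough}, applied in $H$, gives
\[
\int_{E\subset H}\Theta\dd E\le n^{Cnd_0}\int_0^\infty\ell^{\,n+d_0-1}|K_{H,\ell}|^{d_0}\dd\ell\le n^{Cnd_0}\norm{f_H}_{n+1}^{n+1}.
\]
Integrate in $H$, use \eqref{eq:DPP}, and write $H=E\oplus F$, where $F$ is a uniformly distributed $d_0$-dimensional subspace of $E^\perp$. Since $d_0\le C\log n$,
\begin{equation}\label{eq:Theta}
\int_{G_{n,k}}\int_{F\subset E^\perp}\Theta(E,E\oplus F)\dd F\dd E\le C^{n^2}.
\end{equation}

Now fix $E\notin\Omega(L_0)$ and put $m=m(E)$. There are $x\in E$ and an ellipsoid $\mathcal E\subset x+E^\perp$ of volume $me^{L_0}$ with $\int_{\mathcal E}f>m/2$. Fix $F$, and let $b=|P_F\mathcal E|$ and $u(y)=f_{E\oplus F}(x+y)$ for $y\in F$. Then $\int_{P_F\mathcal E}u\ge m/2$. As $\Phi_\ell$ is non-increasing in $\ell$ and $n+d_0=n'+d$,
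\[
|\{u>\ell\}|\le\Phi_\ell\le(2n\Theta)^{1/n'}\ell^{-1-d/n'}.
\]
With $\ell_0=m/(4b)$, it follows that
\[
\frac m2\le b\ell_0+\int_{\ell_0}^\infty|\{u>\ell\}|\dd\ell\le\frac m4+n(2n\Theta)^{1/n'}\ell_0^{-d/n'}.
\]
Thus $\Theta\ge n^{-Cn}m^{n+d_0}b^{-d}$. By \eqref{eq:FT},
\[
\int_{F\subset E^\perp}\Theta\dd F\ge n^{-Cnd_0}e^{-d_0L_0}m^n\ge C^{-n^2}m^n .
\]
Together with \eqref{eq:Theta}, this bounds the contribution of the complement of $\Omega(L_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:int} for $k\le n/3$]
Apply Lemma \ref{lem:tail} on $E$ to $h=|\hat f|$, with $N=n$ and $\Lambda=\Lambda(E)=k^{3/2}Y^{1/(kn)}$. By \eqref{eq:BP} and $\norm f_2\le1$, we have $\int\Lambda^{kn}\dd E\le n^{Ckn}$.

In the coordinates given by the lemma, let $\psi$ be the product of $k$ de la Vall\'ee Poussin kernels. Thus $0\le\hat\psi\le1$, $\hat\psi=1$ on $[-R,R]^k$, $\norm\psi_1\le3^k$ and $\norm\psi_\infty\le(3R)^k$. The Fourier transform of $f_E$ is the restriction of $\hat f$ to $E$, so
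\[
m(E)\le\norm{f_E*\psi}_\infty+\int_{|\xi|>R}h\le3^kR^{k/(n+1)}\norm{f_E}_{n+1}+6\Lambda^{n/2}R^{k-n/2}.
\]
Choose $R$ so that the last term equals $m(E)/2$. With $\gamma=2k/(n-2k)\le2$, this means $R^k=(12/m(E))^\gamma\Lambda^{k(1+\gamma)}$. Hence
\[
m(E)^n\le C^{kn}\big(\Lambda^{kn}\big)^\theta\big(\norm{f_E}_{n+1}^{n+1}\big)^{1-\theta},\qquad\theta=\frac{1+\gamma}{n+1+\gamma}\le\frac3n .
\]
H\"older's inequality and \eqref{eq:DPP} give $\int m(E)^n\dd E\le C^{kn}n^{Ck}\le C'^{\,kn}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:T}]
Theorem \ref{thm:int} gives $\norm{T\one_K}_{n,\infty}\lesssim|K|^{d/n}$, and (i) follows by integrating over level sets. Marcinkiewicz interpolation with the trivial local $L^\infty$ bound gives (iii).

For (ii), the case $r\le n+1$ is Christ's theorem \cite{Ch}, so let $n+1<r<\infty$ and $q=kp'=nr'$. From $\norm{f_E}_r\le\norm f_1^{1/r}\norm{f_E}_\infty^{1/r'}$ we get $\norm{T\one_K}_{q,r}\lesssim|K|^{1/p}$. So $T$ maps $L^{p,1}$ to $L^q(L^r)$ for all such triples. Real interpolation between two triples \cite[Sections 1.18.4 and 1.18.6]{Tr} shows that $T$ maps $L^{p,q}$ to $L^q(L^{r,q})$. Since $p\le q\le r$, we have $L^p\subset L^{p,q}$ and $L^{r,q}\subset L^r$.
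\end{proof}

\section{Bounds for marginals}\label{sec:marg}

Theorem \ref{thm:main} is the case $t=e$ of the following statement.

\begin{theorem}\label{thm:tail}
Let $k$ be as in Theorem \ref{thm:int}, and let $X$ have a bounded density $f$ on $\R^n$. For each $t>1$ there is $\mathcal A_t\subseteq G_{n,k}$ with $\mu_{n,k}(\mathcal A_t)\ge1-t^{-kn}$ such that, for every $E\in\mathcal A_t$:
\begin{itemize}
\item[(i)] $f_E(x)^{1/k}\le Ct\norm f_\infty^{1/n}$ for all $x\in E$;
\item[(ii)] $\mathbb P(|P_EX-z|\le\varepsilon\sqrt k)\le(Ct\varepsilon\norm f_\infty^{1/n})^k$ for all $z\in E$ and $\varepsilon>0$.
\end{itemize}
\end{theorem}

\begin{proof}
Part (i) is Markov's inequality applied to \eqref{eq:int}. Part (ii) follows because a ball of radius $\varepsilon\sqrt k$ in $E$ has volume at most $(C\varepsilon)^k$.
\end{proof}

The probability is optimal for every $t$, as a variant of the Gaussian example in \cite{DPP} shows. Let $\mathrm{dist}(E,E')$ be the operator norm of $P_E-P_{E'}$. By a result of Szarek, in the form stated in \cite[Proposition 6.4]{DPP}, a ball of radius $\eta\le1$ in $G_{n,k}$ has measure at least $(c\eta)^{kd}$.

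\begin{lemma}\label{lem:sharp}
For $1\le k<n$ and $t\ge1$ there is a Gaussian density $f$ with $\norm f_\infty=1$ and $\mu_{n,k}(\{E:\norm{f_E}_\infty^{1/k}\ge t\})\ge(c/t)^{kn}$.
\end{lemma}

\begin{proof}
Let $a=1/(\sqrt2\,t)$ and $b=a^{-k/d}$. Take $f(x)=\exp(-\pi\langle\Sigma^{-1}x,x\rangle)$, where $\Sigma$ equals $a^2$ on a subspace $E_0\in G_{n,k}$ and $b^2$ on $E_0^\perp$. If $\mathrm{dist}(E,E_0)\le a/b$, then $\langle\Sigma x,x\rangle\le2a^2|x|^2$ on $E$, so $\norm{f_E}_\infty^{1/k}\ge t$. These subspaces have measure at least $(ca/b)^{kd}=c^{kd}a^{kn}$.
\end{proof}

\subsection{Concluding remarks}\label{sec:remarks}

Every subspace is close to one with a bounded marginal. The next statement strengthens \cite[Corollary 6.5]{DPP} in our range of $k$.

\begin{corollary}
Let $f$ and $k$ be as in Theorem \ref{thm:tail}. For every $E\in G_{n,k}$ and $0<\eta\le1$ there is $E'$ with $\mathrm{dist}(E,E')\le\eta$ and
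\[
\norm{f_{E'}}_\infty^{1/k}\le C\eta^{-(n-k)/n}\norm f_\infty^{1/n}.
\]
\end{corollary}

\begin{proof}
For $t=2(c\eta)^{-d/n}$, the complement of $\mathcal A_t$ has smaller measure than the ball of radius $\eta$ about $E$.
\end{proof}

Some lower bound on the codimension is necessary. For each $i$, a Besicovitch set yields an open set of measure at most $2^{-i}$ containing a segment of length $i$ in every direction. The uniform density on the union of these sets has an unbounded marginal on every hyperplane.

The range $2\le d<1000\log_2n$ remains open, and we have not optimized the factor $1000$. Inequality \eqref{eq:int} in codimension $d$, with any finite constant, implies that a set containing a unit $d$-disc in every direction has positive measure. This is the $(n,d)$-Besicovitch conjecture, for which the best known range is $(1+\sqrt2)^{d-1}+d>n$ \cite{Ob10,Li}. Thus the codimension in Theorem \ref{thm:main} cannot be lowered by more than a constant factor without progress on that problem. In our proof, the logarithm arises only from the number of vectors needed in Proposition \ref{prop:par}.

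\begin{thebibliography}{99}
\small
\bibitem{Bo} J. Bourgain, \emph{Besicovitch type maximal operators and applications to Fourier analysis}, Geom. Funct. Anal. 1 (1991), 147--187.
\bibitem{Ch} M. Christ, \emph{Estimates for the $k$-plane transform}, Indiana Univ. Math. J. 33 (1984), 891--910.
\bibitem{DPP} S. Dann, G. Paouris and P. Pivovarov, \emph{Bounding marginal densities via affine isoperimetry}, Proc. London Math. Soc. 113 (2016), 140--162; arXiv:1501.02048.
\bibitem{Dr84} S. W. Drury, \emph{Generalizations of Riesz potentials and $L^p$ estimates for certain $k$-plane transforms}, Illinois J. Math. 28 (1984), 495--512.
\bibitem{Dr86} S. W. Drury, \emph{An endpoint estimate for certain $k$-plane transforms}, Canad. Math. Bull. 29 (1986), 96--101.
\bibitem{FT} H. Furstenberg and I. Tzkoni, \emph{Spherical functions and integral geometry}, Israel J. Math. 10 (1971), 327--338.
\bibitem{Gr} P. T. Gressman, \emph{On multilinear determinant functionals}, Proc. Amer. Math. Soc. 139 (2011), 2473--2484.
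\bibitem{Li} L. Li, \emph{On the positive Lebesgue measure of $(n,k,t)$-sets}, arXiv:2610.33734 (2026).
\bibitem{OS} D. M. Oberlin and E. M. Stein, \emph{Mapping properties of the Radon transform}, Indiana Univ. Math. J. 31 (1982), 641--650.
\bibitem{Ob07} R. Oberlin, \emph{Bounds for Kakeya-type maximal operators associated with $k$-planes}, Math. Res. Lett. 14 (2007), 87--97; arXiv:math/0512377.
\bibitem{Ob10} R. Oberlin, \emph{Two bounds for the X-ray transform}, Math. Z. 266 (2010), 623--644; arXiv:math/0610942.
\bibitem{RV} M. Rudelson and R. Vershynin, \emph{Small ball probabilities for linear images of high-dimensional distributions}, Int. Math. Res. Not. (2015), 9594--9617.
\bibitem{SW} R. Schneider and W. Weil, \emph{Stochastic and Integral Geometry}, Springer, 2008.
\bibitem{Tr} H. Triebel, \emph{Interpolation Theory, Function Spaces, Differential Operators}, North-Holland, 1978.
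\bibitem{Wo} T. Wolff, \emph{An improved bound for Kakeya type maximal functions}, Rev. Mat. Iberoamericana 11 (1995), 651--674.
\end{thebibliography}

\end{document}
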